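# Near-critical percolation with long-range correlated reinforcements

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study site percolation on the triangular lattice in which the sites of a random set $\Xi$ are open with probability $q+\varepsilon$ and all other sites with probability $q$. The set is sampled from a field whose correlations decay like $|v|^{-a}$ and need not be summable. Weinrib and Halperin predicted that such disorder leaves the critical behavior unchanged when $a>3/2$, and changes it when $a<3/2$.

We prove the irrelevance half of this prediction, down to the exponent $3/2$, for weak or sparse reinforcement and fields with a finite-range decomposition. The threshold moves to a value $q_c$ at which there is no percolation. Throughout the critical window, the quenched crossing probabilities have the same scaling limit as in Bernoulli percolation. In particular Cardy's formula holds at $q_c$, and $\nu=4/3$. Neither self-duality nor positive association of the environment is assumed. The conclusion fails for Gaussian fields with $a<3/2$.

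**MSC2020:** 82B43, 82B27, 82B44
**Keywords:** random environment, critical percolation, Harris criterion, universality

## 1 Introduction

### 1.1 Background and motivation

To reinforce a percolation model is to raise the opening probability on a set $\Xi$. If $\Xi$ has bounded gaps, the rest of the lattice can then be made slightly subcritical without destroying the infinite cluster [AG]. The same is true when $\Xi$ consists of independently selected columns [DHKS]. Borel, Sá, Sanchis and Silva [BSSS] took for $\Xi$ the intersections of random rows and columns. They found that, depending on the spacings, the threshold may move, or may stay in place while the transition becomes discontinuous. They ask which features of a more general environment, such as its mixing properties, decide the nature of the transition.

Physics offers a precise answer. Suppose that the correlations of the environment decay like $|v|^{-a}$ with $a<2$. Its average over a box of side $L$ then fluctuates by $L^{-a/2}$, while the critical window of planar percolation has width $L^{-3/4}$. Extending the criterion of Harris [Ha], Weinrib and Halperin [WH, We] concluded that the disorder should be *irrelevant* for $a>3/2$, meaning that it only moves the threshold, and *relevant* for $a<3/2$.

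Relevance is accessible through the entropy argument of Chayes, Chayes, Fisher and Spencer [CCFS]. Irrelevance is harder, because it is a universality statement. For long-range Gaussian fields one knows box-crossing estimates and the location of the threshold [BG, MRV], but these do not identify the scaling limit. Stability results such as [BN, AM] concern disorder that vanishes as the scale grows. Smirnov's proof of Cardy's formula [Sm], like the proof recently announced for Voronoi percolation [OA], rests on exact identities for independent fair colors. Correlated reinforcement destroys these identities.

We prove irrelevance at fixed disorder strength, for every $a>3/2$. As in [AG], we interpolate between models and compensate one parameter by another. Beffara [Be] proposed such an interpolation as a route to universality, and pointed out that it requires a cancellation between pivotal probabilities beyond order $L^{-2}$. We obtain this cancellation and show that it survives long-range dependence.

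### 1.2 The model

Let $\mathbb T=\mathbb Z+e^{i\pi/3}\mathbb Z$. We identify its sites with the hexagons of the dual tiling.

**Definition 1.** A real random field $\phi$ on $\mathbb T$ has **decay exponent $a$** if $\phi=\sum_{j\ge0}\phi^j$, where the **layers** $\phi^j$ are independent and satisfy the following.

1. $\phi^j$ is a translation-equivariant function of i.i.d. labels attached to the sites, and $\phi^j_v$ depends only on the labels within graph distance $2^j$ of $v$.
2. The law of $\phi^j$ is invariant under rotation by $2\pi/3$.
3. For every $m$, $\sup_j2^{ja/2}\|\phi^j_0\|_{L^m}<\infty$.

The basic example is built from a white noise $W$:
$$\phi_v=\int_{1/2}^\infty\int_{\mathbb C}t^{-(a+3)/2}\,\mathbf 1\{|v-y|\le t\}\,W(dy,dt).\tag{1}$$
This Gaussian field has covariance exactly $c_a|v|^{-a}$ for $v\neq0$. Its layers come from dyadic ranges of $t$.

Fix a $C^1$ function $f:\mathbb R\to[0,1]$ with $|f'|\le1$, and a dilution parameter $\rho\in(0,1]$. Given independent uniform variables $V_v$ on $[0,1]$, the **random environment** is
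$$\Xi=\{v:V_v<\rho f(\phi_v)\}.$$
We denote its law by $\mu$. For instance, if $f$ is the normal distribution function and $\rho=1$, then $\Xi$ is an excursion set of $\phi$ plus independent Gaussian noise.

Under $\mathbb P^\Xi_{p,q}$ the sites are open independently, with probability $p$ on $\Xi$ and $q$ off $\Xi$. We write $\mathbb P_u$ for Bernoulli percolation, with $u$ truncated to $[0,1]$.

A **quad** is a polygon with two marked disjoint boundary arcs. It is crossed if the open hexagons join these arcs inside it. For a finite family $\mathbf Q$ of quads, $\mathcal C(L\mathbf Q)$ is the event that all of them, dilated by $L$, are crossed.

### 1.3 Results

#### 1.3.1 Irrelevant disorder

**Theorem 1.** *Let $\phi$ have decay exponent $a>3/2$. There is $\lambda_0>0$ such that, whenever $\varepsilon\in(0,1/3]$ and $\varepsilon\rho\le\lambda_0$, there are constants $q_c$ and $A\in[1/2,2]$ with the following properties.*

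*(a) For every finite family $\mathbf Q$ of quads, as $L\to\infty$,*
$$\sup_{0\le q\le1-\varepsilon}\Big|\mathbb P^\Xi_{q+\varepsilon,q}\big(\mathcal C(L\mathbf Q)\big)-\mathbb P_{\frac12+A(q-q_c)}\big(\mathcal C(L\mathbf Q)\big)\Big|\longrightarrow0\quad\text{in $\mu$-probability.}$$

*(b) For $\mu$-almost every $\Xi$, we have $\mathbb P^\Xi_{q+\varepsilon,q}(0\leftrightarrow\infty)>0$ if and only if $q>q_c$.*

*(c) As $\varepsilon\rho\to0$, $\;q_c=\frac12-\varepsilon\,\mu(0\in\Xi)+o(\varepsilon\rho)$.*

At $q=q_c$, part (a) gives the quenched Cardy formula and the conformal invariance of all joint crossing probabilities. Away from $q_c$, it says that the critical window has width $L^{-3/4+o(1)}$, that is, $\nu=4/3$. The window is described by the near-critical limit of [GPS2]. Thus the limit retains only two numbers from the environment, $q_c$ and $A$.

#### 1.3.2 Relevant disorder

The argument of [CCFS] shows that the exponent cannot be lowered.

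**Theorem 2.** *Let $\phi$ be the field (1) with $0<a<3/2$, and let $f(t)=1/(1+e^{-t})$. Then for all $\varepsilon,\rho>0$, conclusion (a) fails for every $q_c\in(0,1-\varepsilon)$ and $A>0$.*

Section 2 treats a single defect in critical percolation. Section 3 sets up the renormalization in the random environment. Theorems 1 and 2 are proved in Sections 4 and 5, and Section 6 lists what remains open.

## 2 A single defect in critical percolation

### 2.1 Outline of the proof

We join the model to Bernoulli percolation by a curve $q(\lambda)$, $0\le\lambda\le\varepsilon\rho$. By Russo's formula, the derivative of a crossing probability along the curve is a sum of about $L^2$ terms. Each is the effect of a defect at one site, and is a priori of order $L^{-5/4}$. We show that the right choice of $q'(\lambda)$ makes each term $O(L^{-2-\gamma})$.

In a critical medium, the effect of a defect has one term of order $L^{-5/4}$ and one of order $L^{-2}$, and the rest is smaller. Rotation invariance removes the second term, and the choice of $q'$ removes the first. In the random environment, the layers of range larger than $L$ spoil this choice by $L^{-a/2}$. They therefore contribute $L^{-5/4-a/2}$, which is small enough exactly when $a>3/2$.

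### 2.2 Notation and known results

Let $B_r(z)$ be the box of sites within graph distance $r$ of $z$, and let $B_r=B_r(0)$. The **pattern** of $B_r(z)$ records the states of the sites at distance exactly $r$ from $z$, and which of them are joined in the box by open or by closed paths.

Let $\mathcal A(z,d,r)$ be the event that $B_r(z)\setminus B_d(z)$ is crossed by four arms of alternating states, or equivalently by two distinct open clusters of this annulus. For $d\ge r$ it is the sure event. We use the following remark throughout.

**(P)** The pattern of a box containing $B_r(z)$ is a function of the pattern of $B_r(z)$ and the states outside $B_r(z)$. So is a crossing or four-arm event, if $B_r(z)$ avoids the boundary of the quad or annulus. Such a function can depend on the states in $B_d(z)$ only when $\mathcal A(z,d,r)$ occurs.

Write $\nabla_vF$ for the value of $F$ with $v$ open minus its value with $v$ closed. Let $\pi_j(d,r)$ be the $\mathbb P_{1/2}$-probability of $j$ alternating arms in $B_r\setminus B_d$. Besides RSW theory, we use four known results.

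**(F1)** [Ke, SW, No] For $j=4,6$, $\pi_j(d,r)=(d/r)^{(j^2-1)/12+o(1)}$ uniformly as $r/d\to\infty$. Moreover $\pi_4(1,r)\asymp\pi_4(1,d)\pi_4(d,r)$. A site of $B_{r/2}$ is pivotal for a crossing between opposite sides of $B_r$ with probability $\asymp\pi_4(1,r)$.

**(F2)** [Sm, CN, GPS1, KS] Under $\mathbb P_{1/2}$, the joint law of finitely many crossing events has a scaling limit. It is invariant under conformal maps of a simply connected domain containing the quads. Exploration paths converge to $\mathrm{SLE}_6$, together with their driving functions.

**(F3)** [Zh, Theorem 1.1; see also Du] In a doubly connected domain, $\mathrm{SLE}_6$ stopped on reaching the other boundary component is, up to a time change, the conformal image of standard annulus $\mathrm{SLE}_6$. In $\{e^{-T}<|z|<1\}$ this evolution decreases $T$ at unit speed, and the angle of the tip is $\sqrt6$ times a Brownian motion. A point at angle $\vartheta$ from the tip has angular velocity $\cot(\vartheta/2)+O(e^{-2T})$ on the same circle, and $O(e^{-T})$ on the other circle. The error terms are smooth.

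**(F4)** [GPS2; Ke, SS] There is a function $\tau(L)=L^{-3/4+o(1)}$ such that
$$\Theta_{\mathbf Q}(t)=\lim_{L\to\infty}\mathbb P_{1/2+t\tau(L)}(\mathcal C(L\mathbf Q))$$
exists. It increases continuously from $0$ to $1$ in $t$, and it is continuous under small perturbations of the quads.

We can now state the main result of this section. Let $\mathcal V_s$ be the space of signed measures on patterns of $B_s$ that have total mass zero and are invariant under rotation by $2\pi/3$. We give it the total variation norm. Filling $B_{Ns}\setminus B_s$ with independent fair states defines a linear map $\mathcal T:\mathcal V_s\to\mathcal V_{Ns}$ of norm at most one.

Define $\mathsf e_s\in\mathcal V_s$ by $\mathsf e_s(F)=\mathbb E_{1/2}[\nabla_0F]$. Then $\mathcal T\mathsf e_s=\mathsf e_{Ns}$, and $\|\mathsf e_s\|\asymp\pi_4(1,s)$ by (P) and (F1). For $\nu\in\mathcal V_s$, let $[\nu]$ be the distance from $\nu$ to the line $\mathbb R\mathsf e_s$.

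**Proposition 1.** *There are powers of two $N$ and $s_0\ge32$ such that, for $s\ge s_0$ and $\nu\in\mathcal V_s$,*
$$[\mathcal T\nu]\le N^{-2.05}[\nu],\qquad\|\mathsf e_{Ns}\|\ge N^{-1.26}\|\mathsf e_s\|.$$

### 2.3 Four interfaces in an annulus

A **marked annulus** $\Omega$ is a doubly connected lattice domain each of whose boundary components consists of four arcs, alternately open and closed. Let $Z(\Omega)$ be the $\mathbb P_{1/2}$-probability that all four interfaces starting on the outer boundary end on the inner one.

Let $\mathcal X$ be the set $\{x_1<x_2<x_3<x_4<x_1+2\pi\}$ modulo $x\sim(x_3,x_4,x_1+2\pi,x_2+2\pi)$. The arcs $(x_1,x_2)$ and $(x_3,x_4)$ are the open ones. Mapping $\Omega$ onto $\{e^{-T}<|z|<1\}$ gives its **type** $(T,x,y)$, where $x,y\in\mathcal X$ are the outer and inner angles, up to a common rotation.

The first lemma is conformal invariance in the form used in [Du]. We include the passage to rough boundaries.

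**Lemma 1.** *There is a continuous function $Z_T(x,y)$ on $(0,\infty)\times\overline{\mathcal X}^2$, vanishing when two points merge, with the following property. If the types of $\Omega_n$ converge to $(T,x,y)$ and the distance between the two boundary components tends to infinity, then $Z(\Omega_n)\to Z_T(x,y)$.*

*Proof.* Measure distances in the round annulus. Let $\Omega_n^\zeta$ be $\Omega_n$ without a collar of width $\zeta$, marked by radial projection. We first show that $Z(\Omega_n)-Z(\Omega_n^\zeta)\to0$ as $n\to\infty$ and then $\zeta\to0$.

The event defining $Z$ says that each outer arc is joined to an inner arc of the same state. Its complement says that two outer arcs of the same state are joined, possibly through inner arcs. So it suffices to show that, with high probability, every path in $\Omega^\zeta_n$ joining two arcs of its own state extends to the corresponding arcs of $\Omega_n$.

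We use RSW in its conformally invariant form [KS]. A half-annulus of radii $\zeta<\zeta'$ around a boundary point is crossed with probability at most $C(\zeta/\zeta')^c+o(1)$. This bound disposes of paths ending near a marked point, and shows that $Z$ is small when two marked points are close.

Cover the rest of an open arc of $\Omega_n^\zeta$ by finitely many short arcs $J$. In a small half-disc of $\Omega_n^\zeta$ around $J$, explore the successive leftmost disjoint open crossings from $J$ to the semicircle. Every open crossing meets one of them, and by the BK inequality their number is tight, uniformly in $\zeta$. When one of them is found, both the region to its right and the collar are unexplored. It is therefore joined to the arc of $\Omega_n$ with probability at least $1-C\zeta^c-o(1)$. Closed arcs are treated in the same way. This proves the claim.

The same argument applies to simply connected marked domains. By (F2), their connection probabilities therefore converge to conformal invariants under Carathéodory convergence.

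Along subsequences, the rescaled $\Omega_n^\zeta$ converge to an annulus with analytic boundary. Explore one interface from the outer boundary until it reaches the inner one. If it first disconnects a marked point, the event fails. By (F2) and (F3), the explored curve has a conformally invariant limit law. What remains is a simply connected marked domain. Hence $\lim_nZ(\Omega_n^\zeta)$ depends only on the limiting type. Letting $\zeta\to0$ gives the convergence. Since it holds along all convergent sequences of types, the limit is continuous. ∎

For $x\in\mathcal X$, put
$$G(x)=\prod_{i<j}\sin^{1/3}\frac{x_j-x_i}2,\qquad S(x)=e^{i(x_1+x_2+x_3+x_4)/2}.$$
A rotation by $\vartheta$ multiplies $S$ by $e^{2i\vartheta}$.

**Lemma 2.** *There are $c_0\in\mathbb R$ and $c_2\in\mathbb C$ such that, uniformly in $x,y$ and $T\ge1$,*
$$Z_T(x,y)=G(x)G(y)\Big[c_0e^{-5T/4}+e^{-2T}\operatorname{Re}\big(c_2\overline{S(x)}S(y)\big)\Big]+O(e^{-9T/4}).$$

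*Proof. Step 1: an equation for $Z$.* Grow the interface from one of the eight marked points for a short time. By the Markov property, Lemma 1 and (F2), $Z$ is a local martingale for the motion of the type described in (F3). By locality, that description applies on either circle. Hence the generator of each of these eight motions annihilates $Z$ in the sense of distributions. The average of the eight equations is
$$\partial_TZ=\tfrac18(\mathcal L_x+\mathcal L_y)Z+\mathbf b_T\cdot\nabla Z,\qquad\mathcal L=3\sum_i\partial_i^2+\sum_{i\ne j}\cot\frac{x_i-x_j}2\,\partial_i,$$
where $\mathbf b_T$ is smooth and $|\mathbf b_T|\le Ce^{-T}$.

This equation is parabolic, so $Z$ is smooth away from collisions. By Itô's formula, $Z$ is a bounded martingale for the corresponding diffusion, and it vanishes at the first collision. Let $P_t$ be the semigroup of $\frac18(\mathcal L_x+\mathcal L_y)$ killed at collisions. Removing the drift $\mathbf b$ by Girsanov's theorem gives
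$$\|Z_{T+t}-P_tZ_T\|_\infty\le Ce^{-T}\|Z_T\|_\infty,\qquad0\le t\le1.\tag{2}$$

*Step 2: the spectrum.* The operator $\mathcal L$ is of Calogero–Sutherland type, as observed by Cardy [Ca]. Write $c_{ij}=\cot\frac{x_i-x_j}2$. The identity $c_{ij}c_{ik}+c_{ji}c_{jk}+c_{ki}c_{kj}=-1$ gives $\mathcal LG=-5G$. Hence
$$\mathcal D:=G^{-1}(\mathcal L+5)G=3\sum_i\partial_i^2+2\sum_{i<j}c_{ij}(\partial_i-\partial_j),$$
and $\mathcal D$ is symmetric in $L^2(\mathcal X,G^4dx)$.

Consider the symmetrizations of $e^{i\mathbf n\cdot x}$, where $n_1\ge\dots\ge n_4$ lie all in $\mathbb Z$ or all in $\mathbb Z+\frac12$. They span a self-conjugate algebra separating the points of $\mathcal X$. Expanding $\cot(\vartheta/2)\sin(k\vartheta/2)$ in cosines shows that $\mathcal D$ is triangular on them for the dominance order, with diagonal entries $-E_{\mathbf n}$, where
$$E_{\mathbf n}=3\sum_in_i^2+2\sum_{i<j}(n_i-n_j).$$
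We obtain an orthonormal basis of eigenfunctions $J_{\mathbf n}$, which are trigonometric polynomials of degree $O(|\mathbf n|)$. The constant has $E=0$, the functions $S^{\pm1}$ have $E=3$, and all others have $E\ge9$.

By Bernstein's inequality, $|J_{\mathbf n}|$ exceeds half its maximum on a ball of radius $c/|\mathbf n|$. So $\|J_{\mathbf n}\|_\infty$ grows at most polynomially. Each $GJ_{\mathbf n}$ is a bounded eigenfunction of $\mathcal L$ vanishing at collisions, and hence an eigenfunction of the killed semigroup of $\mathcal L$. These functions determine measures on $\mathcal X$. The kernel of that semigroup is therefore
$$\sum_{\mathbf n}e^{-(5+E_{\mathbf n})t}G(x)J_{\mathbf n}(x)\overline{J_{\mathbf n}(x')}G(x')^3\,dx'.$$

The decay rates of $P_t$ are thus $(10+E_{\mathbf n}+E_{\mathbf n'})/8$. If $\varphi$ is bounded and invariant under common rotations, the terms of rate $13/8$ vanish, and
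$$P_t\varphi=e^{-5t/4}\Pi_0\varphi+e^{-2t}\Pi_2\varphi+O(e^{-19t/8}\|\varphi\|_\infty).\tag{3}$$
Here $\Pi_0$ and $\Pi_2$ are bounded projections, onto the spans of $G(x)G(y)$ and of $G(x)G(y)\big(\overline{S(x)}S(y)\big)^{\pm1}$ respectively.

*Step 3: summation.* Let $\varphi_1=Z_1$ and $\varphi_k=Z_k-P_1Z_{k-1}$, so that $Z_n=\sum_{k\le n}P_{n-k}\varphi_k$. By (2), (3) and Gronwall's lemma, $\|Z_n\|_\infty\le Ce^{-5n/4}$. Then (2) gives $\|\varphi_k\|_\infty\le Ce^{-9k/4}$ and
$$Z_T=\sum_{k\le T}P_{T-k}\varphi_k+O(e^{-9T/4}).$$
Insert (3), and extend the convergent sums $\sum e^{5k/4}\Pi_0\varphi_k$ and $\sum e^{2k}\Pi_2\varphi_k$ to infinity. ∎

We next separate the contributions of the two boundaries. Write $\Omega=D\setminus K$ with $0\in K$. Let $g_D$ map $D$ onto the unit disc, with $g_D(z)\sim z/r_D$ at $0$. Let $g_K$ map $\mathbb C\setminus K$ onto the exterior of the disc, with $g_K(z)\sim z/r_K$ at infinity. Here $r_D,r_K>0$. These maps send the marked points to angles $x^D$ and $y^K$.

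**Lemma 3.** *Suppose that $B_t\subset D$, $K\subset B_r$, $t\ge64r$, $r_D\asymp t$ and $r_K\asymp r$. Then the expansion of Lemma 2 for the type of $\Omega$ remains valid, with error $O((r/t)^{9/4})$, when $(e^{-T},x,y)$ is replaced on its right side by $(r_K/r_D,x^D,y^K)$.*

*Proof.* Let $g$ map $\Omega$ onto the round annulus. For $\varphi$ holomorphic on $\Omega$, let $\langle\varphi\rangle$ be the mean of $\varphi\circ g^{-1}$ over a centered circle. It does not depend on the circle.

Put $j_D=\log(r_Dg_D/z)$ and $j_K=\log(r_Kg_K/z)$. By the distortion theorems, $j_D=O(r/t)$ near $\partial K$ and $j_K=O(r/t)$ near $\partial D$. So both have mean $O(r/t)$.

The functions $\varphi_D=\log(g_D/g)$ and $\varphi_K=\log(e^{-T}g_K/g)$ are single-valued. Their real parts vanish on $\partial D$ and on $\partial K$ respectively, so their means are imaginary. Taking means in
$$\varphi_D-\varphi_K=T+\log(r_K/r_D)+j_D-j_K$$
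gives $e^{-T}=(1+O(r/t))\,r_K/r_D$. It also shows that, after a rotation of $g$, both $\langle\varphi_D\rangle$ and $\langle\varphi_K\rangle$ are $O(r/t)$.

The maximum principle now gives $\operatorname{Re}\varphi_D\le C$ and $\operatorname{Re}\varphi_K\ge-C$. A mean-zero function that is bounded on one side has bounded Fourier coefficients. Each of these harmonic functions therefore has gradient $O(e^{-T})$ on the circle where it vanishes.

So $x^D$ and $y^K$ are the images of $x$ and $y$ under circle maps within $O(r/t)$ of the identity in $C^1$. Each factor in the expansion changes by a factor $1+O(r/t)$. ∎

### 2.4 Proof of Proposition 1

Let $N$ be a large power of four. We perform two independent explorations.

For the outer one, reveal the boundary sites of $B_{Ns}$. Follow inward every interface that starts between two of them, until it returns or is about to reveal a site of $B_t$. Do this for $t=Ns/2,Ns/4,\dots,8\sqrt Ns$, and stop at the first $t$ for which at most four interfaces are unfinished.

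For the inner one, reveal the boundary sites of $B_{s+1}$ and follow the interfaces outward within $B_r$. Do this for $r=2s,4s,\dots,\sqrt Ns/8$, with the same stopping rule.

Since $\nu$ has mass zero, a configuration of $B_{Ns}\setminus B_s$ contributes to $\mathcal T\nu$ only on $\mathcal A(0,s,Ns)$. If an exploration stops with fewer than four interfaces, there is no contribution. If an exploration never stops, there are six arms over half of the scales and four arms over the other half. By (F1) this has probability at most
$$N^{-\frac12(\frac{35}{12}+\frac54)+o(1)}\le N^{-2.08}.$$

In the remaining case, the unexplored region between the two explorations is a marked annulus $\Omega=D\setminus K$ as in Lemma 3. The pattern of $B_{Ns}$ takes one of two values $\sigma^+$ or $\sigma^-$, according to whether the open arcs of $\partial D$ are joined in $D$. These two values are determined by the outer exploration.

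Let $\chi$ be the indicator that the open arcs of $\partial K$ are joined in $K$. It is a function of the pattern of $B_s$ and of the inner exploration. The conditional probability of $\sigma^+$ equals $\chi Z(\Omega)$ plus a term independent of the pattern of $B_s$. Hence
$$\mathcal T\nu=\mathbb E\big[\nu(\chi)\,Z(\Omega)\,(\delta_{\sigma^+}-\delta_{\sigma^-})\big]+O(N^{-2.08}\|\nu\|),$$
where the expectation is restricted to both explorations stopping with four interfaces.

For fixed $N$, the possible types lie in a compact set. So for large $s$, Lemmas 1–3 allow us to replace $Z(\Omega)$ by its expansion, with error $O((r/t)^{9/4})$. The ratios $r/s$ and $Ns/t$ have six-arm tails, and $35/12>9/4$. Thus $\mathbb E(r/t)^{9/4}\le CN^{-9/4}$.

Each term of the expansion is a function of $K$ times a function of $D$, so its expectation factorizes. The second term contains the factor
$$\mathbb E\big[\nu(\chi)\,r_K^2\,G(y^K)S(y^K)\big].$$
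This vanishes, since rotation by $2\pi/3$ both preserves it and multiplies it by $e^{4\pi i/3}$. The first term is a multiple of a signed measure $\mathsf m$ that does not depend on $\nu$. Therefore
$$\mathcal T\nu=c(\nu)\,\mathsf m+O(N^{-2.08}\|\nu\|).$$

For large $N$, (F1) gives $\|\mathcal T\nu\|\le N^{-1.24}\|\nu\|$ and $\|\mathcal T\mathsf e_s\|\ge N^{-1.26}\|\mathsf e_s\|$. Hence $|c(\nu)/c(\mathsf e_s)|\le CN^{0.02}\|\nu\|/\|\mathsf e_s\|$. Subtracting $\frac{c(\nu)}{c(\mathsf e_s)}\mathcal T\mathsf e_s$ from $\mathcal T\nu$ gives $[\mathcal T\nu]\le CN^{-2.06}\|\nu\|$. Apply this to $\nu$ minus the nearest multiple of $\mathsf e_s$. ∎

## 3 Renormalization in the random environment

From now on $a>3/2$, and $N,s_0$ are those of Proposition 1. Choose $\gamma\in(0,1/50)$ with
$$H:=\tfrac34+2\gamma<\tfrac a2,\qquad\text{and put}\qquad\beta=\frac\gamma{100},\quad\eta=\frac\beta{100},\quad\alpha=\tfrac54-\eta.$$
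Scales $d,r,s,t,R$ are powers of two. Constants $C$ may depend on $N$, $s_0$, $\gamma$ and the law of $\phi$. They never depend on the constant $M$ introduced below.

A **background** assigns parameters $(\lambda_v,q_v)$ to each site. Given further independent uniform variables $U_v$, the site $v$ is open if
$$U_v\le q_v+\varepsilon\mathbf 1\{\varepsilon V_v<\lambda_vf(\phi_v)\}.$$
Given $\phi$, the sites are thus independent, and open with probabilities $q_v+\lambda_vf(\phi_v)$. Our model is the constant background $(\varepsilon\rho,q)$. We call the value $(0,\frac12)$ **fair**. The symbols $\mathbb P$ and $\mathbb E$ refer to all the variables together.

### 3.1 Controlling the environment

The **inner variables** of $B_r(z)$ are the uniform variables in $B_r(z)$, together with the labels in $B_{3r/4}(z)$ of the layers with $2^j\le r/10$. They influence nothing outside $B_r(z)$. Let $\mathcal F(z,r)$ be generated by all the other variables, and let
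$$\psi^r=\sum_{2^j>r/10}\phi^j.$$
Estimates conditional on $\mathcal F(z,r)$ are meant for all values of the remaining variables, and with an *arbitrary* deterministic function in place of $\psi^r$.

We call $B_r(z)$ **good** if $|\psi^r|\le r^{-H}$ on $B_{r/2}(z)$, and **bad** otherwise. Put $X(z,r)=1$ if the box is good, and $X(z,r)=r^4$ if it is bad.

**Lemma 4.** *Let $B_d(z')\subset B_{r/2}(z)$. If $B_r(z)$ is good, then given $\mathcal F(z,r)$, the box $B_d(z')$ is bad with probability at most $Cd^{-10}$. In particular $X(z',d)$ has a bounded second moment. The same holds without conditioning. In all cases,*
$$\mathbb E[X(z',d)\mid\mathcal F(z,r)]\le1+C/d+(d/r)^4X(z,r).\tag{4}$$

*Proof.* On $B_{r/2}(z)$, the field $\psi^d-\psi^r$ depends only on inner variables, and its $L^m$ norm is at most $C_md^{-a/2}$. If the large box is good and the small one is bad, this field exceeds $cd^{-H}$ in absolute value at one of $Cd^2$ sites. Apply Markov's inequality with $m$ large. If the large box is bad, (4) is trivial. ∎

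A **weight** is a variable $w=bf(\phi_0)+c$, and we write $|w|=|b|+|c|$. Fix a weight and a constant background. Put $h(1)=2|w|$. For $r\ge2$, let $h(r)$ be the least constant such that
$$\big|\mathbb E[w\nabla_0F\mid\mathcal F(0,r)]\big|\le h(r)X(0,r)$$
for every function $F$ of the pattern of $B_r$ with $|F|\le1$. Clearly $h(r)\le2|w|$. By (P) and (4), $h(r)\le Ch(d)$ for $d\le r$.

Fix a scale $R$ and a number
$$u\in I_R:=\big[\tfrac12-R^{-3/4-\beta},\ \tfrac12+R^{-3/4-\beta}\big].$$

**Definition 2.** Let $M\ge1$. A $C^1$ curve $q(\cdot)$ on $[0,\lambda]$ with $q(0)=u$ is **$M$-admissible** if, at each point of its graph, the weight $f(\phi_0)+q'$ satisfies $h(r)\le Mr^{-2-\gamma}$ for all $r\le R$.

In particular $|q'|\le M$. Let $\Gamma$ be the union of the graph and the segment from $(0,\frac12)$ to $(0,u)$, and put
$$\delta=M\lambda+R^{-\beta/4}.$$

### 3.2 Technical lemmas

Throughout this subsection we fix an $M$-admissible curve, and all backgrounds take values in $\Gamma$.

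We also fix at most twelve half-planes bounded by lines in lattice directions. In applications they are the ones that cut out one or two boxes, and no constant depends on them. An **$r$-cell** consists of the sites in a half-open rhombus of the grid $r\mathbb T$ that lie on prescribed sides of these half-planes. Cells are nested and have diameter at most $2r$. At most $Crd$ sites of an $r$-cell are within distance $d$ of its complement. A background is **$r$-flat** if it is constant on $r$-cells.

**Lemma 5.** *If $\delta$ is small enough, the following hold for $r\le R$ and $r$-flat backgrounds.*

*(a) For $d\le r$,*
$$\mathbb E[\mathbf 1_{\mathcal A(z,d,r)}X(z,d)\mid\mathcal F(z,r)]\le C(d/r)^\alpha X(z,r).$$

*(b) Change the background on one $r$-cell, containing $z$. Given $\mathcal F(z,8r)$, the law of the pattern of $B_{8r}(z)$ changes in total variation by at most $C\delta r^{-\beta/2}X(z,8r)$. If both values lie on the graph of the curve, it changes by at most $C\delta r^{-\gamma}X(z,8r)$.*

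*Proof.* We first show that (a) at scale $r$ implies (b) at scale $r$. Move the value on the cell along $\Gamma$, and let $F$ be a function of the pattern with $|F|\le1$.

Along the graph, the derivative of the conditional mean of $F$ is the sum, over $v$ in the cell, of the conditional means of $(f(\phi_v)+q')\nabla_vF$. Let $d$ be the largest scale such that $B_d(v)$ lies in the cell, or $d=1$ if there is none. Condition on $\mathcal F(v,d)$, and use admissibility, (P), (a) and (4). The term of $v$ is at most
$$CMd^{-2-\gamma}(d/r)^\alpha X(z,8r).$$
At most $Crd$ sites have a given $d$, and $\alpha>1+\gamma$. So the sum is at most $CMr^{-\gamma}X(z,8r)$.

Along the segment, (a) bounds the derivative by $Cr^{2-\alpha}X(z,8r)$. Since $|u-\frac12|r^{2-\alpha}\le R^{-\beta/4}r^{-\beta/2}$, this proves (b).

We now prove by induction that, for suitable constants $K$ and $r_0$ and all $r_0\le r\le R$,
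$$\mathbb E[\mathbf 1_{\mathcal A(z,r/K,r)}X(z,r/K)\mid\mathcal F(z,r)]\le K^{-\alpha}X(z,r).\tag{5}$$
By iteration and (4), the bound (5) up to scale $r$ gives (a) at scale $r$, with $C$ depending on $K$ and $r_0$. Below $r_0$, (a) follows from (4) alone. So we may use (b) at scale $d=r/K$.

Make fair, one at a time, the $d$-cells meeting $B_{r/4}(z)\setminus B_{20d}(z)$. By (P), (b) and (4), the left side of (5) is at most
$$\pi_4(20d,r/4)+C(K,r_0)\,\delta X(z,r)+C/d+K^{-4}X(z,r).$$
Choose $K$ large using (F1), then $r_0$ large, and then $\delta$ small. ∎

Next we compare the effect of a weight with an element of $\mathcal V_{2s}$. Fix a point $(\lambda,q)$ of the graph and a weight $w$, and let $h$ refer to these. Use the background $(\lambda,q)$ on $B_s$ and the fair one outside, and replace $\psi^{16s}$ by a deterministic function $\psi$. Let $\nu^\psi$ be the signed measure $F\mapsto\mathbb E[w\nabla_0F]$ on patterns of $B_{2s}$.

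Let $s_k=s_0N^k$, and assume that $R=s_n$. Write $\nu_k$ for $\nu^0$ at scale $s=s_k$. By rotation invariance, $\nu_k\in\mathcal V_{2s_k}$.

**Lemma 6.** *Let $\delta$ be as in Lemma 5, let $s=s_k\le R$, and put*
$$\mathrm{err}_k=\delta s^{-\beta/2}h(s/2)+s^{-H-\alpha}\Big(|b|+\lambda\sum_{t\le s}t^2h(t)\Big).$$
*Then*
$$h(16s)\le\|\nu_k\|+C\,\mathrm{err}_k+C|w|s^{-4},\tag{6}$$
$$\|\nu_{k+1}-\mathcal T\nu_k\|\le C\,\mathrm{err}_k\qquad(k<n).\tag{7}$$

*Proof. Step 1: changing a distant cell.* Suppose that the background is $(s/32)$-flat and equals $(\lambda,q)$ on $B_s$. Change it on an $(s/32)$-cell outside $B_s$, containing $z$. Let $F$, with $|F|\le1$, depend on the disjoint boxes $B_{s/2}$ and $B_{s/4}(z)$ only through their patterns.

Given all variables that are inner for neither box, the two boxes are independent. The change in $\mathbb E[w\nabla_0F]$ is then the integral of $F$ against a product of two signed measures. By Lemma 5(b), it is at most
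$$C\delta s^{-\beta/2}h(s/2)\,X(0,s/2)X(z,s/4).\tag{8}$$
By Lemma 4, the product of the last two factors has bounded mean, both inside a larger good box and without conditioning.

*Step 2: removing the large layers.* We claim that if $\psi$ makes $B_{16s}$ good, then
$$\|\nu^\psi-\nu^0\|\le Cs^{-H-\alpha}\Big(|b|+\lambda\sum_{t\le s}t^2h(t)\Big).\tag{9}$$
For $0\le\vartheta\le1$ and $|F|\le1$, we have
$$\frac d{d\vartheta}\nu^{\vartheta\psi}(F)=b\,\psi_0\,\mathbb E[f'(\phi_0)\nabla_0F]+\lambda\sum_{v\in B_s\setminus\{0\}}\psi_v\,\mathbb E[wf'(\phi_v)\nabla_0\nabla_vF].$$
By Lemma 5(a), the first expectation is $O(s^{-\alpha})$, and those with $v\in B_4$ are $O(|w|s^{-\alpha})$.

For any other $v$, choose $t$ so that its distance from $0$ lies in $[4t,8t)$. Then $\nabla_vF$ vanishes unless both $\mathcal A(v,1,t)$ and $\mathcal A(0,32t,s)$ occur. Condition on $\mathcal F(0,32t)$.

- If $B_{32t}$ is good, integrate first over the inner variables of $B_t$, and then over those of $B_t(v)$. This gives the bound $Ch(t)t^{-\alpha}X(0,t)X(v,t)$, to which Lemma 4 applies.
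- If $B_{32t}$ is bad, use the trivial bound $C|w|$.

In both cases the conditional expectation is at most
$$C\big(h(t)t^{-\alpha}+|w|t^{-4}\big)X(0,32t)\,\mathbf 1_{\mathcal A(0,32t,s)}.$$
By Lemmas 4 and 5(a), its mean is at most $C(h(t)+|w|t^{\alpha-4})s^{-\alpha}$. There are at most $Ct^2$ sites for each $t$, and $|\psi_v|\le s^{-H}$. Since $|w|\le h(1)$, summation gives (9).

*Step 3: conclusion.* For (6), the last term covers the case in which $B_{16s}$ is bad. If it is good, make $B_{5s}\setminus B_s$ fair, using (8) a bounded number of times. Given $\mathcal F(0,16s)$, the weight and the states in $B_{2s}$ are then independent of the states outside. So the conditional mean of $w\nabla_0F$ is at most $\|\nu^\psi\|$ in absolute value, and (9) applies.

For (7), start from $\nu_{k+1}$ and make $B_{Ns}\setminus B_s$ fair, using (8) at most $CN^2$ times. The result is the mean of $\mathcal T\nu^\psi$, where $\psi$ is the sum of the intermediate layers. For good $\psi$, use (9). Bad $\psi$ have probability at most $Cs^{-10}$, and for them $\|\nu^\psi-\nu^0\|\le C(|b|+\lambda|w|s^2)$. ∎

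### 3.3 Building the curve

Write $e_k=\mathsf e_{2s_k}$ and $\ell_k(\nu)=\nu(\operatorname{sign}e_k)/\|e_k\|$. Then
$$\ell_k(e_k)=1,\qquad|\ell_k(\nu)|\,\|e_k\|\le\|\nu\|,\qquad\|\nu-\ell_k(\nu)e_k\|\le2[\nu].$$
Let $A_k(\lambda,q)$ and $\tilde A_k(\lambda,q)$ be the values of $\ell_k(\nu_k)$ for the weights $1$ and $f(\phi_0)$ respectively. Both are polynomials in $(\lambda,q)$.

**Proposition 2.** *There are $M$ and $\lambda_0>0$ such that, for all large $R=s_n$, all $u\in I_R$ and all $\varepsilon\rho\le\lambda_0$, the solution of*
$$q'=-\tilde A_n(\lambda,q)/A_n(\lambda,q),\qquad q(0)=u,$$
*exists on $[0,\varepsilon\rho]$ and is $M$-admissible. Along it, for $k\le n$,*
$$|A_k-1|\le C\delta\le\tfrac12,\qquad|A_n-A_k|+|\tilde A_n-\tilde A_k|\le Cs_k^{-\beta/4},\tag{10}$$
*and for the weight $1$,*
$$\|\nu_k-A_ke_k\|\le Cs_k^{-5/4-\beta/3}.\tag{11}$$

*Proof.* Suppose that the solution exists and is $M$-admissible on $[0,\lambda]$, with $\delta$ small. We improve the constant at $\lambda$. For $\lambda=0$ no assumption is needed, since Lemma 5 then uses only the segment.

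By (7) and Proposition 1, for every weight,
$$[\nu_{k+1}]\le N^{-2.05}[\nu_k]+C\,\mathrm{err}_k,\qquad|\ell_{k+1}(\nu_{k+1})-\ell_k(\nu_k)|\le\frac{2[\nu_k]+C\,\mathrm{err}_k}{\|e_{k+1}\|}.\tag{12}$$

*General weights.* Lemma 5(a) gives $h(r)\le C|w|r^{-\alpha}$. Hence
$$\mathrm{err}_k\le C(|b|+\delta|c|)\,s_k^{-5/4-\beta/3}.$$
For the weight $1$ we also have $\|\nu_0-e_0\|\le C\delta$, since all opening probabilities are within $C\delta$ of $\frac12$. So (12) shows that $[\nu_k]$ satisfies the same bound as $\mathrm{err}_k$. As $\|e_k\|\ge C^{-1}s_k^{-5/4-\eta}$, the increments of $\ell_k(\nu_k)$ are at most $C(|b|+\delta|c|)s_k^{-\beta/4}$. This proves (10) and (11), and shows that $|q'|\le C$.

*The weight $f(\phi_0)+q'$.* The differential equation says that $\ell_n(\nu_n)=0$. Let
$$m=\max_{r\le R}r^{2+\gamma}h(r).$$
Since $H+\alpha>2+\gamma$, we have $\mathrm{err}_k\le C(1+\delta m)s_k^{-2-\gamma}$. This is where $a>3/2$ is needed.

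By (12), $[\nu_k]$ satisfies the same bound. Summing the second inequality of (12) backward from $n$ gives
$$|\ell_k(\nu_k)|\,\|e_k\|\le C(1+\delta m)\sum_{j\ge k}N^{1.26(j+1-k)}s_j^{-2-\gamma}\le C(1+\delta m)s_k^{-2-\gamma}.$$
Now (6) yields $m\le C_*(1+\delta m)$, where $C_*\ge1$ does not depend on $M$. Take $M=4C_*$. Then take $\lambda_0$ small and $R$ large, so that $\delta$ meets all the requirements above and $C_*\delta\le\frac12$. We obtain $m\le M/2$.

For fixed $R$, the quantity $m$ is continuous in $(\lambda,q,q')$, and $A_n\ge\frac12$ along an admissible solution. The set of $\lambda$ up to which the solution exists and is $M$-admissible is therefore nonempty, open and closed in $[0,\varepsilon\rho]$. ∎

## 4 Irrelevant disorder - proof of Theorem 1

In this section $\lambda=\varepsilon\rho$. For $R=s_n$, let $q_R(u)$ be the endpoint of the curve of Proposition 2. It is continuous in $u\in I_R$.

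### 4.1 Locating the threshold

**Lemma 7.** *There are $q_c$ and $A\in[1/2,2]$ such that, as $R\to\infty$, uniformly in $u\in I_R$,*
$$q_R(u)=q_c+(A^{-1}+o(1))(u-\tfrac12)+O(R^{-3/4-\gamma/2}).$$

*Proof.* Let $F$ be the indicator of a crossing between two opposite sides of $B_{16R}$. Let $\Phi(\lambda,q)$ be its mean when the background is $(\lambda,q)$ on $B_R$ and fair outside. By Lemma 5(b),
$$\Phi(\lambda,q_R(u))=\Phi(0,u)+O(R^{-\gamma}).\tag{13}$$
Put $\Pi=\partial_q\Phi(0,\frac12)$, which is $R^{3/4+o(1)}$ by (F1). We claim that for $q\in q_R(I_R)$,
$$\partial_q\Phi(\lambda,q)=(A_n(\lambda,q)+o(1))\,\Pi.\tag{14}$$

The left side is $\sum_{z\in B_R}\mathbb E[\nabla_zF]$. Take $s=s_k\asymp R^{1-\beta/20}$. By Lemma 5(a), the sites with $B_s(z)\not\subset B_R$ contribute $O(sR^{1-\alpha})=o(\Pi)$.

For any other site $z$, make the background fair outside $B_s(z)$. This uses (8) at most $C(R/s)^2$ times. Then apply (9) and (11). We get
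$$\mathbb E[\nabla_zF]=A_k\,\mathbb E_{1/2}[\nabla_zF]+O\big((R/s)^2s^{-5/4-\beta/3}\big).$$
The error is $O(R^{-5/4-\beta/10})$, so (14) follows from (10). The same argument at $\lambda=0$ gives $\partial_q\Phi(0,u)=(1+o(1))\Pi$ for $u\in I_R$.

For $R'\ge R$, the curve defining $q_{R'}(\frac12)$ is also admissible at scale $R$. So (13) with $u=\frac12$ also holds for $q_{R'}(\frac12)$. The increasing function $\Phi(\lambda,\cdot)$ has slope at least $\Pi/3$ on $q_R(I_R)$. On that interval it varies by $R^{-\beta+o(1)}$ on each side of $\Phi(0,\frac12)$. Hence
$$|q_{R'}(\tfrac12)-q_R(\tfrac12)|\le CR^{-\gamma}/\Pi.$$
Thus $q_R(\frac12)$ converges to a limit $q_c$, and the intervals $q_R(I_R)$ shrink to $q_c$.

By (10) and the continuity of each $A_k$, the functions $A_n(\lambda,\cdot)$ converge uniformly on these intervals to a constant $A$. Integrating (14) and using (13) finishes the proof. ∎

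### 4.2 From annealed to quenched

Fix $u\in I_R$, and let $\omega$ be the configuration in a background with values on the graph of its curve. Let $\omega'$ be a second configuration, in the constant background $(\lambda,q_R(u))$. It uses the same $\phi$ and $V$, and independent variables $U'_v$, which we also count as inner. Let $\mathcal A^2(z,d,r)$ be the event that both configurations lie in $\mathcal A(z,d,r)$. Let $\bar r$ be the largest power of two not exceeding $r^{1-\gamma/5}$.

**Lemma 8.** *If $\lambda_0$ is small enough, the following hold for $r\le R$ and $\bar r$-flat backgrounds.*

*(a) For $d\le r$,*
$$\mathbb E[\mathbf 1_{\mathcal A^2(z,d,r)}X(z,d)\mid\mathcal F(z,r)]\le C(d/r)^{12/5}X(z,r).$$

*(b) Suppose that the background is $d$-flat, where $\bar r\le d\le r/16$. Let $F,F'$ be indicators depending on $B_r(z)$ only through its pattern. Changing the background on the $d$-cell of $z$ changes $\mathbb E[F(\omega)F'(\omega')\mid\mathcal F(z,r)]$ by at most*
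$$C\big(d^{-\gamma}+(d/r)^{12/5}\big)X(z,r).$$

*Proof.* First, (a) implies (b) at the same scale. Let $F_0'$ be the value of $F'$ when $B_{8d}(z)$ is opened in $\omega'$. It is $\mathcal F(z,8d)$-measurable, so Lemma 5(b) controls the change in the mean of $FF_0'$. By (P), the variable $F\cdot(F'-F_0')$ can change only on $\mathcal A^2(z,8d,r)$.

As in Lemma 5, it now suffices to prove by induction that (a) holds with $d=r/K$ and $C=1$, for suitable new constants $K,r_0$ and all $r\ge r_0$.

Set the background to $(0,u)$ on the $\bar r$-cells meeting $B_{r/4}(z)\setminus B_{4r/K}(z)$. In this annulus, $\omega$ becomes independent of $\omega'$ and of $\mathcal F(z,r)$. Applying Lemma 5(a) to each configuration, the conditional probability of $\mathcal A^2(z,r/K,r)$ is then at most $CK^{-2\alpha}X(z,r)$. Since $2\alpha>12/5$, we can choose $K$ and $r_0$ so that this term and the two error terms from (4) add up to at most $\frac12K^{-12/5}X(z,r)$.

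It remains to bound the cost of the change. For large $r$, apply (b) at scale $r/K$ to each of the at most $Cr^{2\gamma/5}$ cells. The total is at most
$$C(K,r_0)\,r^{2\gamma/5-12\gamma/25}X(z,r).$$
This is less than $\frac12K^{-12/5}X(z,r)$ once $r$ exceeds some $r_1$. For $r\le r_1$, the change alters some site with probability at most $CM\lambda_0r_1^2$, and we take $\lambda_0$ small. ∎

### 4.3 Conclusion

*Proof of Theorem 1(a).* Fix $t\in\mathbb R$. Given $L$, choose $R=s_n\asymp L^{1/(1+2\beta)}$ and $u=\frac12+t\tau(L)$. Since $\tau(L)=R^{-3/4-3\beta/2+o(1)}$, we have $u\in I_R$. By Lemma 7,
$$q_L:=q_R(u)=q_c+(t+o(1))\tau(L)/A.\tag{15}$$
Write $Y(\mathbf Q)=\mathbb P^\Xi_{q_L+\varepsilon,q_L}(\mathcal C(L\mathbf Q))$.

Starting from $\mathbf Q_0=\mathbf Q$, make each quad slightly shorter and wider, twice. This gives families $\mathbf Q_1$ and $\mathbf Q_2$ with
$$\mathcal C(L\mathbf Q_0)\subset\mathcal C(L\mathbf Q_1)\subset\mathcal C(L\mathbf Q_2).$$
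Choose them in general position, so that no point lies on a boundary in all three families. Since $R=o(L)$, every box $B_R(z)$ avoids the boundaries of $L\mathbf Q_i$ for at least one $i$.

Now $\mathbb E\,Y(\mathbf Q)^2$ is the probability that both $\omega$ and $\omega'$ lie in $\mathcal C(L\mathbf Q_0)$. Set the background of $\omega$ to $(0,u)$ on those $\bar R$-cells near the quads that contain a site $z$ with $B_R(z)$ avoiding the boundaries of $L\mathbf Q_0$. Then enlarge both events to $\mathcal C(L\mathbf Q_1)$ and do the same. Repeat with $\mathbf Q_2$.

At the end, $\omega$ has law $\mathbb P_u$ on the quads and is independent of $\omega'$. By Lemma 8(b), the total error is at most
$$C(L/\bar R)^2R^{-12\gamma/25}\le CR^{-\gamma/25}.$$
Therefore
$$\mathbb E\,Y(\mathbf Q)^2\le\Theta_{\mathbf Q_2}(t)\,\mathbb E\,Y(\mathbf Q_2)+o(1).$$

The same argument with $F'=1$ gives $\mathbb E\,Y(\mathbf Q)\le\Theta_{\mathbf Q_2}(t)+o(1)$. Longer and narrower quads give the corresponding lower bound. By (F4), the first two moments of $Y(\mathbf Q)$ tend to $\Theta_{\mathbf Q}(t)$ and its square. Hence $Y(\mathbf Q)\to\Theta_{\mathbf Q}(t)$ in probability.

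Both terms in part (a) increase with $q$, and $\Theta_{\mathbf Q}$ is a continuous distribution function. Convergence for each fixed $t$, together with (15), therefore gives convergence of the supremum. ∎

*Proof of Theorem 1(b).* At $q_c$, part (a) and inclusion–exclusion show that the joint law of finitely many crossing events has the same limit as under $\mathbb P_{1/2}$. An infinite open path from the origin crosses, in the short direction, one of four rectangles around the origin at each scale $4^iL$, $1\le i\le k$. By RSW, the limiting probability of this is at most $(1-c)^k$. So there is no percolation for $q\le q_c$.

Now let $q>q_c$. Let $b_L(q)$ be the annealed probability of a closed crossing of $B_{2L}\setminus B_L$. By part (a), $b_L(q)\to0$.

A closed crossing at scale $100L$ contains two at scale $L$, in annuli at distance at least $10L$, taken from a bounded list of pairs. With $\psi^L$ removed, these two events are independent. Outside an event of probability $CL^{-10}$, removing $\psi^L$ changes the opening probabilities in $B_{200L}$ by at most $L^{-H}$. Hence
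$$b_{100L}(q+2L^{-H})\le Cb_L(q)^2+CL^{-10}.$$

Given $q'>q$, iteration from a large $L$ gives $\sum_kb_{100^kL}(q')<\infty$. A closed circuit around the origin whose diameter is of order $100^{k+1}L$ crosses one of a bounded number of annuli at scale $100^kL$. By Borel–Cantelli, there are only finitely many such circuits. So an infinite open cluster exists almost surely at $q'$. By the FKG inequality for $\mathbb P^\Xi_{q'+\varepsilon,q'}$, it contains the origin with positive probability. Monotonicity in $q$ gives the statement for all $q>q_c$ at once. ∎

*Proof of Theorem 1(c).* We have $\frac12-q_R(\frac12)=\int_0^{\varepsilon\rho}\tilde A_n/A_n$. By (10), the integrand equals $\tilde A_k/A_k+O(s_k^{-\beta/4})$. For fixed $k$, this ratio tends to $\mathbb Ef(\phi_0-\psi_0^{16s_k})$ as $\varepsilon\rho\to0$. The latter tends to $\mathbb Ef(\phi_0)=\mu(0\in\Xi)/\rho$ as $k\to\infty$. ∎

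## 5 Relevant disorder - proof of Theorem 2

Choose $a/2<b'<b<3/4$. Let $P_L(q)$ be the annealed probability of a left-right crossing of $[0,L]^2$. Conclusion (a) would imply that $P_L(q_c)\to\frac12$ and $P_L(q_c+L^{-b})\to1$.

Add to the white noise in (1) the function
$$L^{-b'+(a-3)/2}\,\mathbf 1\{|y|\le4L,\ L\le t\le2L\}.$$
Its $L^2$ norm is $O(L^{a/2-b'})$, so the law of $\phi$ changes by $o(1)$ in total variation.

On the square, this shift raises $\phi$ by an amount of order $L^{-b'}$. With high probability $|\phi|\le C\sqrt{\log L}$ there, so $f'(\phi)\ge L^{-o(1)}$. Every opening probability $q_c+\varepsilon\rho f(\phi_v)$ then rises by more than $L^{-b}$. Thus $P_L(q_c+L^{-b})\le P_L(q_c)+o(1)$, a contradiction. ∎

## 6 Final discussion

Theorems 1 and 2 identify the decay of correlations that separates two kinds of reinforcement. One kind only moves the threshold, and the other changes the critical behavior. The rows and columns of [BSSS] with geometric spacings have box averages fluctuating by $L^{-1/2}$, as for $a=1$. They lie on the relevant side, and Theorem 1 does not apply to them.

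Our result has three restrictions. The lattice is triangular, because Section 2 uses (F1)–(F3). The product $\varepsilon\rho$ is small, because the curve must stay near Bernoulli percolation. The field is rotation invariant, because otherwise the second term of Lemma 2 survives; in that case we expect Cardy's formula to hold after a linear change of coordinates.

We do not treat the marginal case $a=3/2$, nor the value $\nu=2/a$ predicted in [WH, We] for $a<3/2$.
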